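\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\jj}{\mathrm{j}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Zeros of polyanalytic and poly slice monogenic polynomials]{\bf Zeros of polyanalytic and poly slice monogenic polynomials\\ and the $PS$-functional calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

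\begin{document}
\maketitle

\begin{abstract}
A complex polynomial of degree $d$ has at most $d$ zeros, and the zeros of a slice monogenic one lie on at most $d$ spheres. In this paper we find the counterparts of these facts in every order of polyanalyticity. A polyanalytic polynomial $\sum_{k=0}^m\bar z^kf_k(z)$, with $\deg f_k\le d$ and $d>m$, has at most $(4m+1)d-5m$ isolated zeros. A poly slice monogenic polynomial with the same degrees has at most $(8m+1)d-5m$ isolated zero spheres, over the quaternions and over every Clifford algebra $\rr_n$. Both coefficients of $d$ are optimal for every $m$, the second one for the quaternions and for $n\geq3$. For the polynomials $\sum_{k=0}^m|z|^{2k}f_k(z)$ with $d>2m$ the maximum is exactly $(4m+1)d$. For $m=1$ the first bound is the theorem of Khavinson and Neumann. The proof rests on the genus bound of Kronheimer and Mrowka. As an application we bound the $S$-spectrum of operators annihilated by a polynomial in the $PS$-functional calculus.
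\end{abstract}

\medskip
\noindent AMS Classification 30G20, 30G35, 30C15, 47A60, 57R95.

\noindent Keywords: Polyanalytic polynomial, poly slice monogenic function, valence problem, Thom conjecture, $PS$-functional calculus, $S$-spectrum.

\tableofcontents

\section{Introduction}

A function is polyanalytic of order $M=m+1$ when it is annihilated by the $M$-th power of the Cauchy-Riemann operator. Equivalently, it has the form $\sum_{k=0}^m\bar z^kf_k(z)$ with holomorphic components $f_k$, see \cite{Balk}. Alpay, Colombo, Diki and Sabadini \cite{ACDS} carried this notion over to Clifford algebras. For their poly slice monogenic functions they obtained a decomposition into components, Cauchy formulas, a Runge theorem and a functional calculus on the $S$-spectrum, called the $PS$-functional calculus.

\medskip
These results can be read off from the components, one at a time. This is not possible for the zeros, and already for polynomials one has to ask what remains of the fundamental theorem of algebra. In order one the answer is classical: a polynomial of degree $d$ has at most $d$ zeros, or at most $d$ spheres containing zeros in the hypercomplex case, see \cite{GP,GM}.

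\medskip
In order two the problem is that of counting the solutions of $\bar z=r(z)$, with $r$ rational of degree $d\geq 2$. This is the lens equation of gravitational lensing. Khavinson and Neumann \cite{KN} proved that there are at most $5d-5$ solutions, and the examples of Rhie \cite{Rhie} show that this is sharp. Their proof follows Khavinson and \'Swi\k{a}tek \cite{KS} and applies Fatou's theorem on attracting cycles to the map $\overline{r}$.

\medskip
In higher order $\bar z$ becomes a multivalued function of $z$, and Fatou's argument breaks down. Khavinson, Lundberg and Perry \cite[Section 1.1]{KLP} posed the problem of estimating the number of zeros of a general polyanalytic polynomial, and proved the B\'ezout-type bound $d^2+m^2$, see also \cite{SZ}. Linear growth in $d$, for fixed $m$, was conjectured for two special families: the harmonic polynomials $p+\overline q$ in \cite{Wil,LLL,Lun}, and the logharmonic polynomials $p\,\overline q$ in \cite{KLP}. The recent preprint \cite{LRZ} also concerns the number of zeros of polyanalytic polynomials. We have not been able to compare its statements with ours, and we claim no priority for anything it contains.

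\medskip
Here we prove that the growth is linear for all polyanalytic polynomials of a given order, and we find its exact rate. Let $N_\cc(d,m)$ be the largest number of isolated zeros of a polyanalytic polynomial of order $m+1$ with components of degree at most $d$. Let $N_{\mathbb A}(d,m)$ be the largest number of isolated zero spheres of such a poly slice monogenic polynomial, where $\mathbb A$ is the algebra $\hh$ of quaternions or a Clifford algebra $\rr_n$ with $n\ge3$. We show that
\begin{align*}
(4m+1)(d-m)&\le N_\cc(d,m)\le(4m+1)d-5m,\\
(8m+1)(d-m)-4m&\le N_{\mathbb A}(d,m)\le(8m+1)d-5m.
\end{align*}
The upper bounds hold for $d>m$ and the lower bounds for $d>3m$. In particular
$$
\lim_{d\to\infty}\frac{N_\cc(d,m)}{d}=4m+1,\qquad \lim_{d\to\infty}\frac{N_{\mathbb A}(d,m)}{d}=8m+1 .
$$
The two sides of each estimate differ by a quantity independent of $d$, and we do not determine the constant term in general. For the reduced polyanalytic polynomials $\sum_{k=0}^m|z|^{2k}f_k(z)$ there is no gap: when $d>2m$ the maximum is exactly $(4m+1)d$.

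\medskip
The proof is topological. The zeros of $P(z,\bar z)$ are the real ones among the $d^2+m^2$ common points of the curve $P(z,w)=0$ and its conjugate. We send each point $(z,w)$ of the curve to the unordered pair $\{\bar z,w\}$, which is a point of $\CP^2$. The image is a smooth immersed surface, not a complex curve. It has degree $d-m$, and one double point for each pair of nonreal intersections. By the theorem of Kronheimer and Mrowka \cite{KM} it must have about $d^2/2$ double points, so that only $O(dm)$ intersections can be real.

Passing to the quotient by complex conjugation is an idea of Arnold \cite{Arnold}, and the theorem of \cite{KM} was applied to real algebraic curves by Mikhalkin \cite{Mik}. Our extremal examples extend the two-scale construction of Rhie. The passage to Clifford algebras uses the scalar part of the normal function of \cite{GP}.

\medskip
The plan of the paper is the following. Section \ref{prel} collects the notation and the known results that we use. In Section \ref{regular} we reduce the counting problem to regular zeros. In Section \ref{complex} we prove the bounds for polyanalytic polynomials and their sharpness. Section \ref{clifford} treats poly slice monogenic polynomials, and Section \ref{calculus} contains the application to the $PS$-functional calculus.

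\section{Preliminary material}\label{prel}

\begin{definition}[Polyanalytic polynomials]
Let $d\ge1$ and $m\ge0$. We denote by $\PP_{d,m}$ the space of complex polynomials $P(z,w)$ of degree at most $d$ in $z$ and at most $m$ in $w$. The space of reduced polynomials is
$$
\RR_{d,m}:=\{Q(z,zw):\ Q\in\PP_{d,m}\}\subset\PP_{d+m,m}.
$$
A \emph{zero} of $P$ is a point $z\in\cc$ with $P(z,\bar z)=0$. Its \emph{order} $\ord_zP$ is the order of vanishing at that point of the function $P(z,\bar z)$. A zero is \emph{regular} if the Jacobian $|P_z|^2-|P_w|^2$ does not vanish at $(z,\bar z)$.
\end{definition}

The function $P(z,\bar z)$ vanishes on an open set only if $P=0$. Hence $\ord_zP$ is the multiplicity of $P$ at $(z,\bar z)$, and it is additive on products. Regular zeros are isolated and persist under small changes of the coefficients.

On the quadric $\CP^1\times\CP^1$ we consider the antiholomorphic involution
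$$
\sigma(z,w):=(\bar w,\bar z).
$$
Its fixed points are the points $(z,\bar z)$ and $(\infty,\infty)$. It maps the curve $P=0$ to the curve $P^*=0$, where $P^*(z,w):=\overline{P(\bar w,\bar z)}$, and so it interchanges the two degrees. We recall that two curves of bidegrees $(a,b)$ and $(a',b')$ without common components have $ab'+a'b$ intersections, counted with multiplicity. A smooth curve of bidegree $(a,b)$, with $a,b\ge1$, is connected and has genus $(a-1)(b-1)$.

The one deep result that we need is the following.

\begin{theorem}[Kronheimer and Mrowka \cite{KM}]\label{Thom}
Let $\Sigma$ be a closed, connected, oriented surface, smoothly embedded in $\CP^2$, whose homology class is $k\ge1$ times the class of a line. Then the genus of $\Sigma$ is at least $(k-1)(k-2)/2$.
\end{theorem}

We call $k$ the degree of the surface, and we use the same word for immersed surfaces.

\medskip
Let $\rr_n$ be the real Clifford algebra generated by anticommuting units $e_1,\dots,e_n$ with $e_\ell^2=-1$. We give it the scalar product $\langle\cdot,\cdot\rangle$ for which the basis $\{e_A\}$ is orthonormal. The variable is a paravector $x=u+\jj v$, where $u,v\in\rr$ and $\jj$ belongs to the unit sphere $\mathbb S$ of the span of $e_1,\dots,e_n$. We put $\bar x=u-\jj v$ and $[x]=u+\mathbb Sv$. The set $[x]$ is called a sphere also when $x$ is real.

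We write $\mathbb A$ for either $\rr_n$ or $\hh$. In the second case $e_1,e_2,e_3$ are the three quaternionic units and $x$ ranges over $\hh$. In both cases left multiplication by $\jj\in\mathbb S$ is a skew-symmetric isometry of $\mathbb A$.

\begin{definition}[Poly slice monogenic polynomials, see \cite{ACDS}]
A left poly slice monogenic polynomial of order $m+1$ and degree at most $d$ is a function
\begin{equation}\label{poly}
F(x)=\sum_{k=0}^m\bar x^k\sum_{j=0}^dx^ja_{jk},\qquad a_{jk}\in\mathbb A.
\end{equation}
We set
$$
Z(F):=\{u+iv\in\cc:\ F(u+\jj v)=0\ \text{ for some }\jj\in\mathbb S\}.
$$
The sphere $u+\mathbb Sv$ is a \emph{zero sphere} of $F$ if $u+iv\in Z(F)$. It is an \emph{isolated zero sphere} if $u+iv$ is an isolated point of $Z(F)$.
\end{definition}

\begin{remark}
If $F$ is a right poly slice monogenic polynomial, then $\overline{F(\bar x)}$ is a left one, where the outer bar is the conjugation of $\mathbb A$. So it is enough to count zeros in the left case.
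\end{remark}

\section{Reduction to regular zeros}\label{regular}

A degenerate zero may disappear under perturbation. The next lemma shows that the perturbation can be chosen so that the total number of zeros does not decrease. Reductions of this kind are used in order two in \cite{KS,KN}.

\begin{lemma}\label{reg}
Let $\mathcal V$ be $\PP_{d,m}$ or $\RR_{d,m}$, and let $P\in\mathcal V$. Let $z_1,\dots,z_s$ be distinct nonzero isolated zeros of $P$, whose orders have sum $\mu\ge1$. Then some element of $\mathcal V$ has at least $\mu$ regular zeros. If moreover $P(0,0)=0$, then some element of $\mathcal V$ has at least $\mu+1$ regular zeros.
\end{lemma}

\begin{proof}
Put $y=w$ if $\mathcal V=\PP_{d,m}$, and $y=zw$ if $\mathcal V=\RR_{d,m}$. In both cases $\mathcal V$ consists of the polynomials of bidegree at most $(d,m)$ in $(z,y)$, and $(z,y)$ are holomorphic coordinates on the torus $(\cc^*)^2$. A substitution $(z,w)\mapsto(\alpha z,\beta w)$, with $\alpha\beta\neq0$, preserves the bidegree in $(z,y)$ and the value at the origin.

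\medskip
Step 1. Suppose that $P$ is irreducible in $\cc[z,y]$. We show that, for some $c\in\cc$, the polynomial $P(z,e^cw)$ has at least $\mu$ regular zeros in $\cc^*$.

Let $X$ be the normalization of the curve $P=0$ in $(\cc^*)^2$. Consider the finitely many points $p\in X$ lying over the points $(z_j,\bar z_j)$. Let $\nu_p$ be the smaller of the orders of vanishing of $z-z(p)$ and $w-w(p)$ at $p$. This is the multiplicity of the branch $p$, so $\sum_p\nu_p=\mu$. On small disjoint discs about these points define
$$
h:=\log (w/\bar z),\qquad h(p)=0.
$$
The function $h$ is harmonic and vanishes to order at least $\nu_p$ at $p$. Since the $z_j$ are isolated zeros, we may assume that $p$ is the only zero of $h$ in its disc.

Let $E\subset\cc$ consist of the critical values of $h$ and of its values over the singular points of the curve. By Sard's theorem $E$ has measure zero. We fix $\theta$ such that $te^{i\theta}\notin E$ for almost every $t\in\rr$.

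The harmonic function $\Im(e^{-i\theta}h)$ does not vanish identically near $p$. Otherwise $e^{-i\theta}h$ would be a real harmonic function with an isolated zero. Its zero set therefore contains at least $2\nu_p$ arcs issuing from $p$, disjoint except for $p$. On each arc $e^{-i\theta}h$ is real, and it vanishes only at $p$. So, for all small $t>0$, each arc contains a point where $h=te^{i\theta}$ or $h=-te^{i\theta}$. We choose such a $t$ with $\pm te^{i\theta}\notin E$. There are at least $2\mu$ arcs, so one of these two values, say $c$, is taken at $\mu$ or more points.

These are smooth points of the curve at which $w=e^c\bar z$. They give distinct nonzero zeros of $P(z,e^cw)$. Since $c\notin E$, we have $|w'/w|\ne|z'/z|$ at these points, where the prime denotes the derivative in a local coordinate of $X$. From $P_zz'+P_ww'=0$ and $(P_z,P_w)\ne(0,0)$ we get $|zP_z|\ne|wP_w|$, that is $|P_z|\ne|e^cP_w|$. Thus the zeros are regular.

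\medskip
Step 2. In general write $P=P_1\cdots P_r$, with irreducible factors in $\cc[z,y]$, possibly repeated. Let $\mu_i=\sum_j\ord_{z_j}P_i$, so that $\sum_i\mu_i=\mu$. By Step 1 there are numbers $c_i$ such that $P_i(z,e^{c_i}w)$ has $\mu_i$ regular zeros in $\cc^*$, which we select. Put
$$
\widetilde P(z,w):=\prod_{i=1}^rP_i(\alpha_iz,e^{c_i}\overline{\alpha_i}w)\in\mathcal V .
$$
The parameter $\alpha_i\in\cc^*$ multiplies the zeros of the $i$-th factor by $\alpha_i^{-1}$. The zero set of each factor is closed and nowhere dense. So, for generic $\alpha_1,\dots,\alpha_r$, no selected zero of one factor is a zero of another. Then $\widetilde P$ has at least $\mu$ regular zeros in $\cc^*$.

\medskip
Step 3. If $P(0,0)=0$, then $\widetilde P(0,0)=0$. Since $\mu\ge1$, the Jacobian of $\widetilde P$ is a nonzero real polynomial. Take $\zeta$ close to $0$ at which it does not vanish. Then $\widetilde P-\widetilde P(\zeta,\bar\zeta)$ keeps the $\mu$ regular zeros, slightly displaced, and has one more at $\zeta$.
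\end{proof}

\section{Zeros of polyanalytic polynomials}\label{complex}

\subsection{Immersed surfaces in the projective plane}

We identify $\CP^2$ with the space of unordered pairs of points of $\CP^1$. The pair $\{a,b\}$ has affine coordinates $(a+b,ab)$. We define the smooth map
$$
\Pi:\CP^1\times\CP^1\to\CP^2,\qquad \Pi(z,w):=\{\bar z,w\}.
$$
The fibers of $\Pi$ are the orbits of $\sigma$, and $\Pi$ is a local diffeomorphism outside the fixed points of $\sigma$.

The pairs containing a given point form a line in $\CP^2$. Its preimage under $(a,b)\mapsto\{a,b\}$ is the union of one fiber of each ruling. Hence, if $z$ and $w$ are meromorphic functions on a compact Riemann surface $X$, the map $\Pi(z,w):X\to\CP^2$ has degree
\begin{equation}\label{degree}
\deg \bar z+\deg w=\deg w-\deg z .
\end{equation}

We need Theorem \ref{Thom} in the following form.

\begin{lemma}\label{genus}
Let $X$ be a closed, connected, oriented surface of genus $g$, and let $f:X\to\CP^2$ be a smooth immersion of degree $k\ge1$. Assume that the multiple points of $f$ are $\delta$ transverse double points and at most one further point $o$. Assume that near $o$, in a smooth chart with values in $\cc^2$, the sheets of $f$ are $2r$ smooth complex curves with distinct tangents, of which $r$ carry the complex orientation and $r$ the opposite one. If there is no such point put $r=0$. Then
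$$
2(g+\delta+r)\ge(k-1)(k-2).
$$
\end{lemma}

\begin{proof}
Take small disjoint balls about the multiple points. At a double point the surface meets the boundary sphere in a Hopf link. With any orientation of its components, this link is the oriented boundary of an annulus in the sphere.

At $o$ the link is isotopic to the link of the $2r$ tangent lines. The latter consists of $2r$ fibers of the Hopf fibration $S^3\to\CP^1$, of which $r$ are oriented positively and $r$ negatively. Join the corresponding points of $\CP^1$ by $r$ disjoint arcs, each with one positive and one negative endpoint. The preimages of the arcs are $r$ disjoint annuli. Suitably oriented, they have the link as their oriented boundary.

Now remove the $2\delta+2r$ discs lying in the balls, glue in the $\delta+r$ annuli and smooth the corners. We get a connected, oriented, embedded surface of genus $g+\delta+r$. Its degree is still $k$, because the changes take place inside balls. The statement follows from Theorem \ref{Thom}.
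\end{proof}

\begin{lemma}\label{generic}
Let $d,m\ge1$.

(I) For almost every $P\in\PP_{d,m}$ all the zeros are regular, and the curve $A\subset\CP^1\times\CP^1$ defined by $P$ meets $\sigma(A)$ transversally.

(II) For almost every $P\in\RR_{d,m}$ all the zeros are regular, and $A$ meets $\sigma(A)$ transversally in $(\cc^*)^2$.
\end{lemma}

\begin{proof}
Both spaces contain the constants, so $(P,z)\mapsto P(z,\bar z)$ is a submersion. By the parametric transversality theorem, all the zeros of almost every $P$ are regular. At a regular zero the tangent lines of $A$ and $\sigma(A)$ are
$$
P_z\,dz+P_w\,dw=0,\qquad \overline{P_w}\,dz+\overline{P_z}\,dw=0,
$$
and they are distinct.

Now let $p\ne\sigma(p)$, with $p\in(\cc^*)^2$ in case (II). The linear system $\PP_{d,m}$ separates the points of the quadric, and the functions $1,z,zw\in\RR_{d,m}$ separate the points of the torus. Hence the evaluation $P\mapsto(P(p),P(\sigma(p)))\in\cc^2$, taken in local trivializations, is onto. By the same theorem, for almost every $P$ the map $p\mapsto(P(p),P(\sigma(p)))$ is transverse to zero at all such points. This is the required transversality.
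\end{proof}

\subsection{The upper bounds}

\begin{theorem}[Zeros of polyanalytic polynomials]\label{main}
Let $d\ge1$ and $m\ge0$.

(I) If $d>m$, the sum of the orders of the isolated zeros of any $P\in\PP_{d,m}$ is at most
$$
b(d,m):=(4m+1)d-5m .
$$

(II) Any $P\in\RR_{d,m}$ has at most $(4m+1)d$ isolated zeros.
\end{theorem}

\begin{proof}
For $m=0$ this is the fundamental theorem of algebra, so let $m\ge1$. In case (I) we may assume, after a translation, that the origin is not a zero. In case (II) there is nothing to prove if the origin is the only isolated zero. So, by Lemma \ref{reg}, it is enough to bound the number of regular zeros of the elements of each space. Regular zeros persist, and hence it is enough to do this for almost every $P$. We take $P$ as in Lemma \ref{generic}, we let $N$ be its number of zeros, and we put $B=\sigma(A)$.

\medskip
Step (I). By Bertini's theorem we may assume that $A$ is a smooth curve of bidegree $(d,m)$ which does not contain $(\infty,\infty)$. It is connected and has genus $g=(d-1)(m-1)$. The curve $B$ has bidegree $(m,d)$. So $A\cap B$ consists of $d^2+m^2$ points, and exactly $N$ of them are fixed by $\sigma$.

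Let $f$ be the restriction of $\Pi$ to $A$. On $A$ we have $\deg z=m$ and $\deg w=d$, so $f$ has degree $d-m\geq1$ by \eqref{degree}.

The map $f$ is an immersion. This is clear at the points not fixed by $\sigma$. At a fixed point, the first affine coordinate $\bar z+w$ of $f$ has Jacobian $|w'|^2-|z'|^2$ in a local coordinate of $A$. This is not zero, because the zero is regular.

Two distinct points $p,p'\in A$ have the same image if and only if $p'=\sigma(p)$. Such a $p'$ exists exactly when $p$ is a point of $A\cap B$ not fixed by $\sigma$. Since $\Pi\circ\sigma=\Pi$, the two sheets through $f(p)$ are the images of the germs of $A$ and $B$ at $p$ under the local diffeomorphism $\Pi$. So they are transverse. Thus the multiple points of $f$ are $\delta$ transverse double points, where
$$
2\delta=d^2+m^2-N .
$$
Lemma \ref{genus} gives
$$
2(d-1)(m-1)+d^2+m^2-N\ \ge\ (d-m-1)(d-m-2),
$$
which is the inequality $N\le4dm+d-5m$.

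\medskip
Step (II). Write $P(z,w)=Q(z,zw)$, with $Q(z,y)=\sum_{j=0}^dz^jq_j(y)$. For almost every $P$ the following holds. The curve $X=\{Q=0\}$ in the quadric with coordinates $(z,y)$ is smooth of bidegree $(d,m)$, so that it has genus $g=(d-1)(m-1)$. The polynomials $q_0$ and $q_d$ have degree $m$, with roots $y_1,\dots,y_m$ and $y_1',\dots,y_m'$, and the $2m$ numbers $y_i$, $\overline{y_i'}$ are nonzero and distinct.

The curve $A$ has bidegree $(d+m,m)$, and it is the image of $X$ under $(z,y)\mapsto(z,y/z)$. Over $z\in\cc^*$ this map is an isomorphism. It sends the $m$ points $(0,y_i)$ to $p_0=(0,\infty)$, and the $m$ points $(\infty,y'_i)$ to $\sigma(p_0)=(\infty,0)$.

In the coordinates $(z,\omega)=(z,1/w)$ at $p_0$, the curve $A$ has $m$ smooth branches, with tangents $z=y_i\omega$. The curve $B$ also has $m$ smooth branches at $p_0$. They are the images under $\sigma$ of the branches of $A$ at $\sigma(p_0)$, and their tangents are $z=\overline{y'_i}\,\omega$. So $A$ and $B$ have intersection number $m^2$ at $p_0$, and by symmetry at $\sigma(p_0)$.

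These two points are the only points of $A$ with $z\in\{0,\infty\}$, and the only points of $B$ with $w\in\{0,\infty\}$. Hence all the other points of $A\cap B$ lie in the torus. They are transverse intersections, and their number is
$$
(d+m)^2+m^2-2m^2=d^2+2dm .
$$
Exactly $N$ of them are fixed by $\sigma$.

Let $f:X\to\CP^2$ be the map $X\to A$ followed by $\Pi$. It has degree $(d+m)-m=d$. As in Step (I), it is an immersion, and apart from $o=\Pi(p_0)$ its multiple points are $\delta$ transverse double points, with $2\delta=d^2+2dm-N$.

We use the local inverse of $\Pi$ at $p_0$ as a chart near $o$. The sheets of $f$ through $o$ are then the $m$ branches of $A$ and the $m$ branches of $B$. The former carry the complex orientation. The latter carry the opposite one, because $\sigma$ is antiholomorphic. Lemma \ref{genus} with $r=m$ gives
$$
2(d-1)(m-1)+(d^2+2dm-N)+2m\ \ge\ (d-1)(d-2),
$$
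that is $N\le4dm+d$.
\end{proof}

\begin{remark}\label{bezout}
The reduction to generic $P$ and the count of $A\cap B$ in Step (I) do not use the assumption $d>m$. So, for all $d,m\ge1$, the sum of the orders of the isolated zeros of $P\in\PP_{d,m}$ is at most $d^2+m^2$. This is the bound of \cite{KLP}, with orders.
\end{remark}

A zero with $|P_z|<|P_w|$ is an attracting fixed point of the antiholomorphic correspondence $z\mapsto\bar w$ defined by $P(z,w)=0$. When $A$ is smooth, the function $w$ has $2m(d-1)$ critical points on $A$, by the Riemann-Hurwitz formula. So Fatou's inequality, which is the starting point of \cite{KN} for $m=1$, holds for every $m$.

\begin{corollary}[Fatou's inequality for correspondences]
Let $d>m\ge1$. Any $P\in\PP_{d,m}$ has at most $2m(d-1)$ zeros at which $|P_z|<|P_w|$.
\end{corollary}

\begin{proof}
Such zeros persist, so we may assume that all the zeros are regular and that the monomial $z^dw^m$ occurs in $P$. This monomial dominates at infinity. By the argument principle, the numbers $N_\pm$ of zeros with positive and negative Jacobian satisfy $N_+-N_-=d-m$. Hence $2N_-\le b(d,m)-(d-m)=4m(d-1)$.
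\end{proof}

\subsection{Sharpness}

\begin{theorem}[Extremal polynomials]\label{sharp}
Let $m\ge1$.

(I) If $d>2m$, the largest number of isolated zeros of an element of $\RR_{d,m}$ is exactly $(4m+1)d$.

(II) If $d>3m$, some element of $\PP_{d,m}$ has exactly $(4m+1)(d-m)$ zeros.
\end{theorem}

\begin{proof}
Let $d>2m$ and $a(y)=\prod_{k=1}^m(y-k)$. For large $R$ consider
$$
P(z,w)=R^{-1/2}z^da(zw/R^2)-a(zw)\in\RR_{d,m},
$$
and, for $r>0$,
$$
\rho(r)=R^{-1/2}r^d|a(r^2/R^2)|-|a(r^2)| .
$$
The two terms of $\rho$ have no common zero, and $\rho$ has finitely many zeros. The circle $|z|=r$ contains $d$ zeros of $P$ if $\rho(r)=0$, and none otherwise. In particular $P$ has finitely many zeros.

Let $r_s=\sqrt{s/2}$ for $s=1,\dots,2m+1$, so that $a(r_s^2)=0$ exactly when $s$ is even. For large $R$ the sign of $\rho(r_s)$ is $(-1)^s$. Since $d-1/2>2m$, the sign of $\rho(Rr_s)$ is $(-1)^{s+1}$. So $\rho$ alternates in sign along
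$$
r_1<\dots<r_{2m+1}<Rr_1<\dots<Rr_{2m+1},
$$
and it has at least $4m+1$ zeros. Hence $P$ has at least $(4m+1)d$ zeros, and exactly this number by Theorem \ref{main} (II). This proves (I). Statement (II) follows from the inclusion $\RR_{d-m,m}\subset\PP_{d,m}$.
\end{proof}

\begin{remark}
The bounds of Theorems \ref{main} (I) and \ref{sharp} (II) differ by $4m(m-1)$, and for $m=1$ both equal $5d-5$. The polynomial $\prod_{k=1}^m(\Re z-k)+i\prod_{k=1}^m(\Im z-k)$ has $m^2$ zeros, which covers the range $d\le 3m$. Thus $dm/3\le N_\cc(d,m)\le5dm$ for all $d>m\ge1$.
\end{remark}

\section{Zeros of poly slice monogenic polynomials}\label{clifford}

Let $F$ be as in \eqref{poly}. We consider the polynomial
$$
\Phi(z,w):=\sum_{j,k}z^jw^ka_{jk}
$$
with values in $\cc\otimes\mathbb A$. Its components in an orthonormal basis of $\mathbb A$ belong to $\rr[z,w]$. For $z=u+iv$ we write $\Phi(z,\bar z)=F_0+iF_1$, with $F_0,F_1\in\mathbb A$. Then
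$$
F(u+\jj v)=F_0+\jj F_1,\qquad \Phi(\bar z,z)=F_0-iF_1 .
$$
Since $|\jj F_1-\jj'F_1|=|\jj-\jj'|\,|F_1|$, a zero sphere contains exactly one zero when $F_1\neq0$. When $F_1=0$ it consists of zeros.

We extend the scalar product $\cc$-bilinearly and define
\begin{align*}
N_F(z,w)&:=\langle\Phi(z,w),\Phi(z,w)\rangle\in\PP_{2d,2m},\\
G_F(z,w)&:=\langle\Phi(z,w),\Phi(w,z)\rangle^2+\sum_\ell\langle\Phi(z,w),e_\ell\Phi(w,z)\rangle^2\in\PP_{2d+2m,\,2d+2m}.
\end{align*}
In a Clifford algebra the zero set of $N_F$ may be larger than $Z(F)$, and this is why we also need $G_F$.

\begin{lemma}\label{normal}
Let $F\ne0$.

(I) We have $N_F\ne0$. Every point of $Z(F)$ is a zero of $N_F$, and every real point of $Z(F)$ is a zero of order at least $2$.

(II) The set $Z(F)$ is the set of zeros of $G_F$.

(III) Assume that $\mathbb A=\hh$ or $n\geq 3$, and that the coefficients of $F$ lie in a four-dimensional subspace $E\subset\mathbb A$ which is invariant under left multiplication by $e_1,e_2,e_3$. Then $Z(F)$ is the set of zeros of $N_F$.
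\end{lemma}

\begin{proof}
(I) The polynomial $N_F$ is a sum of squares of real polynomials, not all zero. So $N_F\ne0$. We have
\begin{equation}\label{NF}
N_F(z,\bar z)=|F_0|^2-|F_1|^2+2i\langle F_0,F_1\rangle ,
\end{equation}
and this vanishes if $F_0=-\jj F_1$. If $u\in Z(F)$ is real, then $\Phi(u,u)=F(u)=0$. So $N_F$ vanishes at $(u,u)$ to order at least $2$.

(II) By skew-symmetry, $\langle F_0+iF_1,e_\ell(F_0-iF_1)\rangle=-2i\langle F_0,e_\ell F_1\rangle$. Hence
$$
G_F(z,\bar z)=\big(|F_0|^2+|F_1|^2\big)^2-4\sum_\ell\langle F_0,e_\ell F_1\rangle^2 .
$$
This is the product of the minimum and the maximum, over $\jj\in\mathbb S$, of
$$
|F_0+\jj F_1|^2=|F_0|^2+|F_1|^2+2\langle F_0,\jj F_1\rangle .
$$
It vanishes exactly when the minimum does.

(III) Suppose that \eqref{NF} vanishes. If $F_1=0$, then $F_0=0$ and $z\in Z(F)$. Otherwise $F_1,e_1F_1,e_2F_1,e_3F_1$ are orthogonal vectors of equal length, so they form a basis of $E$. The vector $F_0\in E$ is orthogonal to $F_1$ and has the same length. Hence $F_0=-\jj F_1$ for a unit vector $\jj$ in the span of $e_1,e_2,e_3$.
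\end{proof}

\begin{theorem}[Zeros of poly slice monogenic polynomials]\label{slice}
Let $d>m\ge0$.

(I) Let $\mathbb A$ be $\hh$ or any Clifford algebra $\rr_n$. Then a polynomial \eqref{poly} has at most $(8m+1)d-5m$ isolated zero spheres.

(II) Let $\mathbb A$ be $\hh$ or $\rr_n$ with $n\ge3$, and let $d>3m$. Then there is a polynomial \eqref{poly} with finitely many zeros, no two on the same sphere, whose number is at least $(8m+1)(d-m)-4m$.
\end{theorem}

\begin{proof}
Step (I). We may assume that $F\neq0$. Let $I$ be the set of isolated points of $Z(F)$, and let $s$ be the number of isolated zero spheres. A nonreal sphere corresponds to two points of $I$, and a real one to a single point. So Lemma \ref{normal} (I) gives
$$
2s\le\sum_{z\in I}\ord_zN_F .
$$
Write $N_F=P\,R_1\cdots R_r$, where the $R_i$ are the irreducible factors with infinitely many zeros, repeated according to their multiplicity. The curves $R_i=0$ and $R_i^*=0$ have infinitely many common points, so $R_i^*$ is a constant multiple of $R_i$. Thus $R_i$ has bidegree $(k_i,k_i)$ for some $k_i\geq 1$. Put $k=\sum_ik_i$, so that $k\le2m$.

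The polynomial $P$ belongs to $\PP_{2d-k,2m-k}$ and has finitely many zeros. By Theorem \ref{main} (I),
$$
\sum_{z\in I}\ord_zP\le b(2d-k,2m-k)=b(2d,2m)-8k(d+m)+4k^2+4k .
$$
We claim that
$$
\sum_{z\in I}\ord_zR_i\le4k_i(d+m).
$$
Suppose first that $R_i$ does not divide $G_F$. By Lemma \ref{normal} (II), $G_F$ vanishes on $I$. So for $z\in I$ the intersection number of $R_i$ and $G_F$ at $(z,\bar z)$ is at least $\ord_zR_i$, and the claim follows from B\'ezout's theorem. Suppose next that $R_i$ divides $G_F$. Then all the zeros of $R_i$ lie in $Z(F)$, so those lying in $I$ are isolated zeros of $R_i$. By Remark \ref{bezout} the sum of their orders is at most $2k_i^2\le4k_im$. The claim is proved.

Adding these estimates and using $k\le2m\le d+m-1$, we obtain
$$
2s\le b(2d,2m)-4k(d+m-k-1)\le b(2d,2m)=2\big((8m+1)d-5m\big).
$$

\medskip
Step (II). For $\mathbb A=\hh$ take $E=\hh$. For $n\ge3$ take $E=\rr_3(1+e_1e_2e_3)\subset\rr_n$, which is a four-dimensional left ideal of $\rr_3$. Let $b_1,\dots,b_4$ be an orthonormal basis of $E$.

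Put $p=d-m$, so that $p\ge2m+1$. Fix distinct real numbers $t_1,\dots,t_m$ larger than $1/\sin(\pi/(2p))$. Define $U,V\in\rr[z,w]$ by
$$
U\pm iV=\prod_{k=1}^m\big(zw+1\pm it_k(z-w)\big).
$$
For large $R$ let $F$ be the polynomial \eqref{poly} corresponding to
$$
\Phi(z,w)=U(z,w)b_1+V(z,w)b_2+R^{-1/2}z^p\Big(U\Big(\frac zR,\frac wR\Big)b_3+V\Big(\frac zR,\frac wR\Big)b_4\Big).
$$
Then
$$
N_F(z,\bar z)=W(z)+R^{-1}z^{2p}\,W(z/R),\qquad W(z):=\prod_{k=1}^m\big((|z|^2+1)^2-4t_k^2(\Im z)^2\big),
$$
and by Lemma \ref{normal} (III) the zeros of this function form the set $Z(F)$.

The function $W$ is real, and its zeros lie in a compact subset of $\cc^*$. So $W(z)$ and $W(z/R)$ have no common zero for large $R$. It follows that $Z(F)$ lies on the finitely many rays where $z^{2p}$ is real. On each of these rays $N_F$ is a polynomial in $|z|$ which does not vanish at the origin. Hence $Z(F)$ is finite. The values of $U\pm iV$ at $(z,\bar z)$ are $\prod_k(|z|^2+1\mp2t_k\Im z)$, and they do not vanish simultaneously. So $\Phi(z,\bar z)\ne0$, and every zero sphere contains exactly one zero of $F$.

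Consider the ray with argument $\theta=l\pi/(2p)$, where $1\le l\le2p-1$. We have $t_k\sin\theta>1$ for every $k$. Therefore
$$
q(r):=W(re^{i\theta})=\prod_{k=1}^m(r^2-2t_kr\sin\theta+1)(r^2+2t_kr\sin\theta+1)
$$
has $2m$ simple positive roots. Choose $0<r_0<\dots<r_{2m}$ such that $q(r_j)$ has sign $(-1)^j$. On the ray, $N_F$ is the real function
$$
q(r)+(-1)^lR^{-1}r^{2p}q(r/R).
$$
For large $R$ its sign at $r_j$ is $(-1)^j$. Since $2p-1>4m$, its sign at $Rr_j$ is $(-1)^{l+j}$. So the ray contains at least $4m$ zeros, and at least $4m+1$ when $l$ is odd. In total $Z(F)$ has at least
$$
4m(2p-1)+p=(8m+1)(d-m)-4m
$$
points in the upper half-plane, and these correspond to distinct spheres.
\end{proof}

\begin{remark}
The bound in Theorem \ref{slice} does not depend on the dimension of the algebra, and the coefficients are allowed to be zero divisors. For $m=0$ the complex and the hypercomplex counts are both equal to $d$. For $m\ge1$ they grow at the different rates $4m+1$ and $8m+1$.
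\end{remark}

\section{Operators annihilated in the $PS$-functional calculus}\label{calculus}

Let $V$ be a real Banach space and let $V_n=V\otimes\rr_n$. As in \cite{ACDS}, we denote by $\mathcal{BC}^{0,1}(V_n)$ the set of paravector operators $T=T_0+\sum_{\ell=1}^ne_\ell T_\ell$ whose components are commuting bounded operators on $V$. We put $\overline T=T_0-\sum_\ell e_\ell T_\ell$. The $S$-spectrum $\sigma_S(T)$ is the set of paravectors $s$ for which
$$
\mathcal Q_s(T):=T^2-2\Re(s)T+|s|^2\mathcal I
$$
is not invertible. It is a union of spheres. On a polynomial \eqref{poly} the $PS$-functional calculus takes the value
$$
F(T)=\sum_{k=0}^m\overline T^k\sum_{j=0}^dT^ja_{jk},
$$
see \cite[Section 5]{ACDS}.

A complex operator annihilated by a polynomial of degree $d$ has at most $d$ points in its spectrum. The following is the analogue for the $PS$-functional calculus.

\begin{theorem}
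Let $d>m\geq 0$.

(I) Let $T\in\mathcal{BC}^{0,1}(V_n)$ have components with real spectrum. Let $F$ be a polynomial \eqref{poly} with $F(T)=0$. Then every sphere of $\sigma_S(T)$ is a zero sphere of $F$. In particular, if $Z(F)$ is finite, then $\sigma_S(T)$ consists of at most $(8m+1)d-5m$ spheres.

(II) For $n\ge3$ and $d>3m$ there are $T$ and $F$ as in (I), with $Z(F)$ finite, such that $\sigma_S(T)$ contains at least $(8m+1)(d-m)-4m$ spheres.
\end{theorem}

\begin{proof}
(I) Let $\mathfrak B$ be the commutative unital Banach algebra generated by $T_0,\dots,T_n$ on the complexification of $V$. The resolvent set of each $T_\ell$ is connected, so the spectrum of $T_\ell$ in $\mathfrak B$ is still real. Hence every character $\chi$ of $\mathfrak B$ defines a paravector
$$
t_\chi=\chi(T_0)+\sum_\ell e_\ell\chi(T_\ell).
$$
The components of $F(T)$ along the basis $\{e_A\}$ are real polynomials in $T_0,\dots,T_n$, and they all vanish. Applying $\chi$ to them, we get $F(t_\chi)=0$.

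Suppose that $[s]$ is not a zero sphere of $F$. Then $t_\chi\notin[s]$ for every $\chi$. So $t_\chi^2-2\Re(s)t_\chi+|s|^2$ is a nonzero paravector, and hence it is invertible. We regard $\mathcal Q_s(T)$ as a $2^n\times2^n$ matrix with entries in $\mathfrak B$. We have just shown that every character maps it to an invertible matrix. Therefore its determinant is invertible in $\mathfrak B$. Thus $\mathcal Q_s(T)$ is invertible on the complexification of $V_n$, and so on $V_n$. This proves that $s\notin\sigma_S(T)$. The last assertion follows from Theorem \ref{slice} (I).

(II) Let $F$ be as in Theorem \ref{slice} (II), with zeros $x_1,\dots,x_N$. Take $V=\rr^N$ and $T=\operatorname{diag}(x_1,\dots,x_N)$. The components of $T$ are real diagonal matrices, $F(T)=0$, and $\sigma_S(T)$ is the union of the $N$ distinct spheres $[x_i]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACDS} D. Alpay, F. Colombo, K. Diki, I. Sabadini, \emph{Poly slice monogenic functions, Cauchy formulas and the $PS$-functional calculus}, J. Operator Theory {\bf 88} (2022), 309--364.

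\bibitem{Arnold} V. I. Arnold, \emph{On the arrangement of ovals of real plane algebraic curves, involutions of four-dimensional smooth manifolds, and the arithmetic of integral quadratic forms}, Funct. Anal. Appl. {\bf 5} (1971), 169--176.

\bibitem{Balk} M. B. Balk, \emph{Polyanalytic Functions}, Mathematical Research 63, Akademie-Verlag, Berlin, 1991.

\bibitem{GP} R. Ghiloni, A. Perotti, \emph{Slice regular functions on real alternative algebras}, Adv. Math. {\bf 226} (2011), 1662--1691.

\bibitem{GM} B. Gordon, T. S. Motzkin, \emph{On the zeros of polynomials over division rings}, Trans. Amer. Math. Soc. {\bf 116} (1965), 218--226.

\bibitem{KLP} D. Khavinson, E. Lundberg, S. Perry, \emph{On the valence of logharmonic polynomials}, in: Recent Progress in Function Theory and Operator Theory, Contemp. Math., Amer. Math. Soc.; arXiv:2302.04339.

\bibitem{KN} D. Khavinson, G. Neumann, \emph{On the number of zeros of certain rational harmonic functions}, Proc. Amer. Math. Soc. {\bf 134} (2006), 1077--1085.

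\bibitem{KS} D. Khavinson, G. \'Swi\k{a}tek, \emph{On the number of zeros of certain harmonic polynomials}, Proc. Amer. Math. Soc. {\bf 131} (2003), 409--414.

\bibitem{KM} P. B. Kronheimer, T. S. Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. {\bf 1} (1994), 797--808.

\bibitem{LLL} S.-Y. Lee, A. Lerario, E. Lundberg, \emph{Remarks on Wilmshurst's theorem}, Indiana Univ. Math. J. {\bf 64} (2015), 1153--1167.

\bibitem{Lun} E. Lundberg, \emph{The valence of harmonic polynomials viewed through the probabilistic lens}, Proc. Amer. Math. Soc. {\bf 151} (2023); arXiv:2201.00788.

\bibitem{LRZ} E. Lundberg, Z. Rosen, T. Zhang, \emph{On the number of zeros of polyanalytic polynomials}, arXiv:2611.13278.

\bibitem{Mik} G. Mikhalkin, \emph{Adjunction inequality for real algebraic curves}, Math. Res. Lett. {\bf 4} (1997), 45--52.

\bibitem{Rhie} S. H. Rhie, \emph{$n$-point gravitational lenses with $5(n-1)$ images}, arXiv:astro-ph/0305166.

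\bibitem{SZ} O. S\`ete, J. Zur, \emph{On the zeros of polyanalytic polynomials}, arXiv:2403.04591.

\bibitem{Wil} A. S. Wilmshurst, \emph{The valence of harmonic polynomials}, Proc. Amer. Math. Soc. {\bf 126} (1998), 2077--2081.

\end{thebibliography}

\end{document}
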